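# Wait-Free Multi-Word Compare-and-Swap in Polylogarithmic Worst-Case Steps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Multi-word compare-and-swap (MCAS) is built from single-word CAS by letting processes help one another. For the known deterministic algorithms, the worst-case bound on the steps of an operation is at least linear in the number $n$ of processes. Sublinear bounds are known only for two words, and only as expected amortized bounds against an oblivious scheduler. We give a deterministic linearizable implementation of $k$-word CAS over $m$ words in which every operation finishes within $(k+\log n)^{O(1)}\log m$ of its own steps, under every schedule. Processes help whole batches of operations at once, and the operations that succeed are chosen by a rounding procedure that tolerates adversarial interference. It follows that hardware double-word CAS can improve the step complexity of a deterministic algorithm by at most a factor polylogarithmic in $n$ and $m$.

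## 1 Introduction

*Multi-word compare-and-swap* (MCAS) takes up to $k$ entries, each consisting of a pointer, an expected value and a new value. If every pointer holds its expected value, all the new values are stored in one atomic action. Otherwise nothing changes. The case $k=2$ covers double compare-and-swap (DCAS) and the Boolean form of RDCSS [HFP02], in which one of the two words is only compared. Processors offer only single-word CAS, so MCAS is implemented by *helping*: an operation publishes a descriptor, and a process that runs into the descriptor finishes the operation for its owner.

Domínguez and Nanevski [DN23] explain why such algorithms are correct. They reduce the linearizability of the RDCSS and MCAS of Harris et al. [HFP02] to a few axioms on how help requests overlap in time. The axioms leave open how much helping an operation may have to do, and in these algorithms it may help others forever. Wait-free algorithms [Her91, AM95, Sun11, FLD15] exclude starvation, but to our knowledge none has a worst-case bound sublinear in the number $n$ of processes.

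The first sublinear bound is due to Giakkoupis, Jafari Giv and Woelfel [GJW21], whose randomized DCAS takes $O(\log n)$ expected amortized steps against an oblivious scheduler. Bencivenga, Giakkoupis and Woelfel [BGW24] improved this to $O(\log\log n)$. We know of no sublinear bound for deterministic algorithms, for the worst case of a single operation, or for three words. We obtain all three together.

**Theorem 1.1.** *There is a deterministic linearizable implementation of an $m$-word memory with read, write and $k$-word CAS, for $n$ processes and from single-word read, write and CAS, in which every operation finishes within*
$$(k+\log n)^{O(1)}\log m$$
*steps of its own process. The implementation of read and $k$-word CAS alone is strongly linearizable.*

Hence any deterministic algorithm that uses $k$-word CAS on $m$ words can be run with single-word CAS, with the steps of each process multiplied by this factor. The result concerns complexity and is not practical. The exponent we obtain exceeds 100, and we do not reclaim memory.

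The natural plan is to help a whole batch of operations at once, by choosing in parallel a large set that do not conflict and applying them together. This plan meets three obstacles.

The first is that a process may be left alone with a batch of size $n$. We therefore keep batches of capacities $2^h,2^{h-1},\dots,1$, where $2^h\ge n$. A process that has done a fixed amount of work and still has no answer also joins the next smaller batch. A counting argument shows that no batch overflows.

The second is that small batches keep changing memory while a large one is being processed, and the scheduler can aim these changes at the chosen set. We therefore make the choice gradually, by repeatedly halving the candidates in a balanced way. Each halving is allowed half as much work as the previous one and is exposed to half as much interference. Interference that seriously damages the candidates must then invalidate a noticeable fraction of the operations they were drawn from. This is also progress, because an MCAS may fail as soon as one of its words changes.

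The third is that a large set must take effect in one CAS, with no time to check it against the latest changes. We leave this check to later readers, and a priority rule keeps the deferred checks from nesting.

Section 2 describes the algorithm. Section 3 states four axioms, derives linearizability from them, and adds plain writes. Section 4 proves the axioms and the step bound. The appendix constructs the subroutines.

## 2 Algorithm Description

### 2.1 Model

There are $n\ge2$ asynchronous processes, any of which may stall forever. A *step* is a read, write or CAS on one word, and local computation is free. Shared memory is unbounded and initially zero. We index it by constant-length tuples of integers. A word holds one value and $O(1)$ integers of $O(\log(n+m+t))$ bits, where $t$ is the number of operations invoked so far.

The implemented object has $m\ge2$ words. Operation *mread* returns the values of up to $k$ words atomically. Operation *mcas* takes up to $k$ entries $(pt,exp,new)$ with distinct pointers and returns a Boolean. An entry may have $new=exp$. We postpone the plain write *mwrite* to Section 3.2.

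Put $h=\lceil\log_2 n\rceil$ and $\kappa=k+1$. A quantity is *small* if it is bounded by a fixed polynomial in $k+h$. A procedure is *cheap* if its number of steps is a small multiple of $\log m$. The algorithm uses small parameters whose values are listed in Section 2.6.

### 2.2 Roots and Requests

A shared word `Root` points to an immutable record. It is changed only by a CAS that installs a fresh record, so the installed records form a sequence: root 0, root 1, and so on.

We add to the object one private word $own_p$ for each process $p$. Each root denotes a *state*, which gives every word a value and a *stamp*. Root 0 denotes the initial values, with all stamps 0.

An *mcas* by $p$ begins by reading the current root. If some word has an unexpected value there, it returns false. If all values are as expected and no entry would change its word, it returns true. Otherwise it becomes a *request* $e$, with the following data:

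- its *birth* $b(e)$, the number of the root it read;
- the set $R_e$, consisting of the words of its entries and $own_p$;
- the set $W_e\subseteq R_e$, consisting of the words with $new\ne exp$ and $own_p$.

Request $e$ is *alive* in root $i\ge b(e)$ if no word of $R_e$ has a stamp above $b(e)$ there. Otherwise it is *dead*. A request $f\neq e$ *hits* $e$ if $W_f\cap R_e\ne\emptyset$. A set of requests is *independent* if no member hits another.

Each root $i\ge1$ has a set $X_i$ of requests, its *winners*, defined in Section 2.5. The state of root $i$ is that of root $i-1$, except that for each $e\in X_i$ the words of $W_e$ receive their new values and the stamp $i$. The value of $own_p$ is immaterial. Stamps never decrease, so a dead request stays dead.

### 2.3 Jobs and Phases

We use the following standard structure [Jay02, FR24].

**Lemma 2.1 (Tree arrays).** *There is an array of $L$ cells, each holding a weight (initially 0) and a payload, in which setting a cell takes $O(\log L)$ steps and taking an immutable* view *takes $O(1)$ steps. Each cell must have a single writer, or be set to the same content by all its writers. A view shows for each cell a content that the cell has held, no older than that of any completed set or earlier view. From a view one obtains the total weight and, for weights in $\{0,1\}$, the $j$-th cell of a given weight, in $O(\log L)$ steps.*

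A *job of class* $r\in\{0,\dots,h\}$ is a deterministic parallel computation on immutable input. It is a sequence of *stages*, each with $C2^r$ *tasks*. A task is a cheap procedure that reads only the input and the outputs of earlier stages, and writes to memory reserved for the job. Each output cell has one correct value, so repeated or late executions of a task are harmless.

Each stage has a tree array in which finished tasks are marked. A running job is always in a *phase*, given by a stage and a view of its array. The number $y\ge1$ of unmarked tasks in that view is the *quota* of the phase. To *advance* the phase, take a new view and let $y'$ be its number of unmarked tasks:

- if $y'=0$, start the next stage with all tasks unmarked, or finish the job;
- if $0<y'\le y/2$, start a new phase with the new view;
- otherwise keep the phase.

Work is distributed by fixed tables. Put $Y=C2^h$, and call a pair in $\{1,\dots,n\}\times\{0,\dots,Y-1\}$ a *label*.

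**Lemma 2.2 (Bundles).** *For each $y\le Y$ one can assign to every label a subset of $\{1,\dots,y\}$, its* bundle, *of size at most $\lceil\log_2(nY)\rceil+2$, so that the bundles of any $y$ distinct labels cover at least $y/2$ elements.*

Processes work in *iterations*. In its $c$-th iteration, counted over all its operations, process $p$ uses the label $(p,\,c\bmod Y)$. It *serves* a phase of quota $y$ as follows. For each $j$ in its bundle, it executes the $j$-th unmarked task of the phase's view and then marks that task.

There is a second kind of phase, which slows down small batches. A *toll of class* $s$ has quota $\Gamma2^s$ and a fresh tree array with $n$ cells. A process serves it by adding one to the weight of its own cell. Advancing a toll ends it if a new view shows a total weight of at least the quota.

### 2.4 Agents

The root records the status of $h+1$ *agents*, numbered $0,\dots,h$. Agents are state machines driven by all processes. Agent $s$ has a *batch* of at most $2^s$ requests, initially empty, and proceeds in *rounds*. Its current round number is $\nu_s$, initially 0, and we set $\nu_{h+1}=0$ throughout.

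Within a round, agent $s$ is first *paying* a toll of class $s$. It is then *working* on jobs of classes $s,s-1,\dots$ in turn. After some job, of class $r$ say, it becomes *ready at class* $r$. The jobs use two subroutines. Put
$$\delta=\frac1{4(h+1)},\qquad \theta=(8\kappa(h+1))^2,\qquad Z=(\kappa(\theta+1)h+1)^3 .$$

**Lemma 2.3.** *Let $H$ be a set of at most $2^h$ requests.*

1. *There is a subset $\mathrm{Halve}(H)$ of size between $(1-\delta)|H|/2$ and $\lceil|H|/2\rceil$ with the following property. If a word lies in $R_e$ for $x$ members of $H$, it does so for at most $x/2+\theta/2$ members of the subset. The same holds for $W_e$.*
2. *If every word lies in $W_e$ for at most $\theta+1$ members of $H$, there is an independent subset $\mathrm{Thin}(H)$ of size at least $|H|/Z$.*

Each job of an agent has a *snapshot*, which is the root just before the one in which the job first appears.

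The first job of a round begins by selecting candidates. Let $w(u)$ be the number of batch members $e$ that are alive in the snapshot and have $u\in W_e$. Let $\Delta\ge1$ be the least power of two that bounds every $w(u)$. A word is *heavy* if $w(u)>\Delta/2$. Let $E$ be the set of alive batch members $e$ for which $W_e$ contains a heavy word. The job then continues as below, with $H=E$ and $j=0$.

A job of class $r$ has a set $H$ with $|H|\le2^r$ and a count $j$ of the halvings done so far. It computes the set $H'$ of members of $H$ that are alive in its snapshot, and applies the first case that fits.

- **(a)** If $2^r\le G$, the agent becomes ready with a single *group*, $H'$.
- **(b)** If $|H'|\le2^{r-1}$, the next job receives $H'$ and $j$.
- **(c)** If $2^j<\Delta$, the next job receives $\mathrm{Halve}(H')$ and $j+1$.
- **(d)** Otherwise the agent becomes ready with $\mathrm{Thin}(H')$, cut into groups of size $G$ and at most one smaller group.

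The parameter $G$ is a power of two, so an agent that is ready at class $r$ has at most $\max(1,2^r/G)$ groups. Always $2^j\le\Delta\le2^h$.

Let $d(u)$ be the number of $e\in E$ with $u\in R_e$. By induction on $j$, a set obtained after $j$ halvings satisfies, for every word $u$,
$$\#\{e:u\in R_e\}\le d(u)/2^j+\theta,\qquad \#\{e:u\in W_e\}\le\Delta/2^j+\theta. \tag{1}$$
In particular Thin is applicable in case (d).

Batches are drawn from tree arrays $Ann[s,\nu]$, each with one cell per process. To *reload*, agent $s$ takes views of the arrays $Ann[s,\nu]$ with $\max(0,\nu_{s+1}-\Lambda)\le\nu\le\nu_{s+1}$. Its new batch consists of the first $2^s$ requests in these views, and is stored simply as the list of views.

### 2.5 Commits

For each class $r$ the root holds an immutable binary trie $Trie_r$, initially empty, that maps words to records (value, stamp). It also holds at most one *open commit* of class $r$, together with that commit's *closing job*.

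An agent $s$ that is ready at class $r$ is *eligible* if

- **(R1)** no open commit has class at most $r$, and
- **(R2)** no agent $s'>s$ is working or ready at a class at most $r$.

The *successor* of root $i-1$ is computed in two parts.

1. Advance every phase. If a toll ends or an agent's job finishes, move that agent to its next status. If a closing job of class $r$ finishes, replace $Trie_r$ by its output and drop the open commit.
2. If some agent is now eligible, the highest one, say agent $s$ at class $r$, *commits*:
   - Add an open commit of class $r$, which saves the number $i$, the agent's groups and the current $h+1$ tries. Start its closing job, of class $r$.
   - Start new rounds for agents $0,\dots,s$, abandoning their tolls, jobs and groups.
   - If the number of commits made by agent $s$ is now a multiple of $B$, reload its batch.

The *winner* of a committed group is its first member $e$, if any, such that no word of $R_e$ has a stamp above $b(e)$ in the saved tries. The set $X_i$ consists of these winners, and is empty if root $i$ has no new commit.

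The winners are not computed when the commit is made. The closing job computes them later, and outputs a copy of $Trie_r$ updated with their writes.

To *look up* a word $u$ in a root, consult its $h+1$ tries and its open commits. In an open commit, at most one group has a member that writes $u$. Compute the winner of that group and see whether it writes $u$. Return the record with the largest stamp found, or the initial value with stamp 0 if there is none.

**Lemma 2.4 (Jobs).** *Lookups are cheap. The jobs of the agents and the closing jobs can be arranged as in Section 2.3, with at most $\Phi$ phases each. The numbers $C$ and $\Phi$ are small and do not depend on $G,\Gamma,B$ or $\Lambda$.*

### 2.6 Procedures and Parameters

```
proc mread(words)
    ρ ← Root;  return the values looked up in ρ

proc mcas(entries)                              // process p
    ρ ← Root
    if some word differs from its exp in ρ: return false
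    if every entry has new = exp: return true
    e ← the request, with b(e) = number of ρ
    for s = h down to 0:                        // level s
        ρ ← Root
        if e is dead in ρ: break
        set cell p of Ann[s, ρ.ν(s+1)] to e, with weight 1   // announce
        repeat T times: iterate()
    ρ ← Root                                    // final read
    return (stamp of own_p in ρ) > b(e)

proc iterate()
    ρ ← Root
    serve every job phase in ρ
    serve every toll in ρ
    tick();  tick()

proc tick()
    ρ ← Root
    CAS(Root, ρ, successor of ρ)
```

The remaining parameters are fixed in the following order, and all are small.

$$
\begin{aligned}
a&=2(h+1)^3\Phi, & I&=2ah, & G&=\text{least power of two}\ge8\theta\kappa IZ,\\
\Gamma&=CG, & \eta^{-1}&=8\kappa ZG, & B&=(h+1)^2/\eta,\\
\Lambda&=3B(h+1), & P&=(2\Lambda+1)(a+1), & T&=P(2\Gamma+1).
\end{aligned}
$$

## 3 Proving Linearizability out of Commit Axioms

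As in [DN23], we isolate the properties from which linearizability follows.

- **(A1)** Every $e\in X_i$ has $b(e)<i$ and is alive in root $i-1$.
- **(A2)** Every $X_i$ is independent.
- **(A3)** A lookup in a root returns the value and stamp of the word in that root's state.
- **(A4)** A request is dead in the root obtained by its final read.

### 3.1 Constructing the Linearization Order

**Theorem 3.1.** *If (A1)–(A4) hold, the implementation of mread and mcas is strongly linearizable.*

*Proof.* An *mread*, or an *mcas* that does not become a request, is placed at its read of `Root`. A request is placed at the CAS that installs the first root in which it is dead. At the CAS installing root $i$ we put the winners first, and then the other requests that die there, each ordered by process number. By (A4), every operation is placed within its duration.

We show by induction that the sequential memory after the operations placed at root $i$ has the values of that root's state. By (A3), operations placed at their reads then return correct results.

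A request that is alive in root $i-1$ finds its expected values there. By (A1) and (A2), every winner therefore succeeds in the sequential execution, which produces the values of root $i$.

Let $e$ be a request of process $p$. By (A4), the earlier requests of $p$ are dead in root $b(e)$, and the later ones are born after the final read of $e$. So between these two points only $e$ can write $own_p$. Hence $e$ returns true exactly if it was a winner.

Finally, let $e$ die in root $i$ without being a winner. Some winner $f$ writes a word $u\in R_e$, and $u\ne own_p$. Both requests are alive in root $i-1$, so they expect the same value in $u$, and $f$ changes that value. By (A2), no other winner writes $u$. Thus $e$ fails in the sequential execution, as it does in the concurrent one.

The operations placed at a step, and their results, depend only on the execution up to that step. Extending the execution therefore only extends the linearization, which is strong linearizability [GHW11]. ∎

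### 3.2 Adding Plain Writes

**Theorem 3.2.** *An object with mread, mwrite and $k$-word mcas on $m$ words can be implemented linearizably from one with mread and $2k$-word mcas on $2m$ words, using $O(k)$ inner operations per operation.*

*Proof.* Represent word $u$ by two inner words $Cur[u]$ and $Last[u]$, each a pair (value, counter). Both start with the initial value and counter 0. The *logical value* of $u$ is the value in $Cur[u]$ if the counters agree, and the value in $Last[u]$ otherwise. Operation *mread* reads the relevant pairs atomically.

Operation *mwrite*$(u,v)$ reads both pairs atomically and returns if the logical value is $v$. Otherwise it makes one attempt to change $Last[u]$ from the pair it read to $v$ with the next counter, and returns.

Operation *mcas* makes up to $k+1$ attempts. An attempt reads all its pairs atomically and returns false if a logical value is unexpected. Otherwise it issues an inner *mcas* that compares all these pairs. For each entry with $new\neq exp$, the inner *mcas* sets $Cur[u]$ to $new$ with the counter of $Last[u]$. On success the operation returns true. After $k+1$ failures it returns false.

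Operations that return after a read or a successful inner *mcas* are placed at that inner operation. If the attempt of an *mwrite* fails, another *mwrite* changed $Last[u]$ in the meantime, and we place the failed one immediately before it.

It remains to place an *mcas* that fails $k+1$ times. It suffices to find a moment in its duration when one of its words has an unexpected logical value. Suppose there is none. Then none of its words $Cur[u]$ changes, since such a change alters the logical value. So each attempt sees some $Last[u]$ change, and one of these changes twice. The *mwrite* making the second change read $u$ after the first change. It saw the expected value and did not return, so it wrote a different value. This is a contradiction. ∎

## 4 Proving the Commit Axioms

### 4.1 Deferred Checks Are Exact

We will use one consequence of (R2) repeatedly:

> **(∗)** If agent $s$ is working or ready at class $r$ in root $i$, then a commit made in root $i$ is by a lower agent and has class less than $r$.

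Indeed, a commit by an agent $s'\ge s$ would have left agent $s$ paying.

**Lemma 4.1.** *Axioms (A1)–(A3) hold. The winner of a group committed in root $i$ is its first member that is alive in root $i-1$.*

*Proof.* We use induction on $i$. Suppose agent $s$ commits at class $r$ in root $i$. Batch members were announced before the batch was loaded, so they were born no later than any snapshot used with that batch. By (A3) for earlier roots, every member $e$ of a group is alive in the snapshot of the agent's last job.

By (∗), all commits after that snapshot and before root $i$ have class less than $r$. By (R1), they have all been closed. So if one of them wrote a word of $R_e$, the saved tries hold a stamp above $b(e)$ for that word. Conversely, every record in a trie stems from an actual write. Thus $e$ passes the winner's test exactly if it is alive in root $i-1$. This gives (A1) and the last claim.

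In case (a) there is at most one winner, and in case (d) the winners belong to an independent set. This gives (A2).

By (R1), a commit is made only after the previous commit of its class has been closed. Hence $Trie_r$ holds, for each word, the latest write by a closed commit of class $r$. All other writes belong to open commits. The lookup takes the latest of all these, which gives (A3). ∎

### 4.2 Bounding Waiting and Interference

The roots that contain a given phase or job form an interval. An iteration *lies within* an interval of roots if `Root` stays in that interval from before the iteration's first step until after its last.

**Lemma 4.2 (Quotas).** *Let a phase have quota $y$.*

1. *Once $y$ iterations have finished serving it, no tick that begins later installs a root containing it.*
2. *Fewer than $y$ iterations lie within the roots containing it.*

*Proof.* Part 1 is immediate for a toll. For a job phase, the iterations of one process that serve it are consecutive. Either some process contributes $Y\ge y$ of them, or all their labels differ. In both cases $y$ distinct labels occur. By Lemma 2.2, a later view shows at most $y/2$ unmarked tasks, so advancing ends the phase.

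For part 2, note that during two consecutive ticks of a process, some tick both begins and succeeds. This is clear if one of the two succeeds. If both fail, the root read by the second was installed after the first began. The tick that replaced this root therefore also began after that point.

Now suppose $y$ iterations lie within the interval, and take the one that is last to finish serving the phase. By part 1, the phase is gone before its two ticks are over. This is a contradiction. ∎

An agent that is ready may have to wait. The next lemma shows that it waits only for a few jobs, none larger than its own.

**Lemma 4.3 (Waiting).** *The roots of a round in which agent $s$ is ready at class $r$ can be split into at most $(h+1)^3$ intervals, each having a job of class at most $r$ that is present in all its roots.*

*Proof.* No agent $s'>s$ starts a new round during a round of agent $s$. So each of them changes status at most $h+2$ times, where a change of class counts as a change of status. Split the roots into at most $h(h+2)+1=(h+1)^2$ segments in which all these statuses are constant. If in a segment some higher agent works at a class at most $r$, its job covers the segment.

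Otherwise, among the ready agents $s'\ge s$, take those of least class $r'\le r$, and let $s^*$ be the highest of them. It satisfies (R2). Consider a tick that installs a root of the segment. No agent $s'\ge s$ commits in this tick, so $s^*$ violates (R1) after part 1 of the successor computation. Thus an open commit of class at most $r'$ exists at that point. By (R1), a commit made in part 2 has smaller class than every commit that is still open.

So every root of the segment has an open commit of class at most $r'$, and the largest such class never increases. It stays the same only while the same commit remains open. Hence at most $h+1$ closing jobs cover the segment. ∎

A round has at most $h+1$ jobs of its own, and each job has at most $\Phi$ phases. Lemma 4.3 therefore yields the following.

**Corollary 4.4.** *From the start of a job of class $r$, the remaining roots of a round can be split into at most $a$ intervals, each having a job phase of class at most $r$ present throughout. A whole round of agent $s$ can be split into at most $a+1$ intervals, each having a phase of quota at most $\Gamma2^s$ present throughout.*

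**Lemma 4.5 (Interference).** *Suppose agent $s$ starts a job of class $r$ with $2^r\ge G$ in root $i$, and ends the same round by committing in root $i^*$. Then roots $i,\dots,i^*-1$ have at most $I2^r/G$ winners in total.*

*Proof.* By (∗), each commit in these roots is by a lower agent and has class less than $r$. So it has at most $2^r/G$ winners. Split the roots as in Corollary 4.4. Fix one interval, its job phase $\varphi$, and one agent $s'<s$.

Suppose $s'$ commits $x+1\ge2$ times in the interval. Each commit after the first ends a round that began in the interval. The tolls of these rounds were served by at least $x\Gamma2^{s'}$ distinct iterations. Each of them read a root containing $\varphi$, and served $\varphi$ before serving the toll.

All this happened before the tick making the last commit began, since the last toll ended in an earlier root. That tick installs a root containing $\varphi$. Lemma 4.2 gives $x\Gamma2^{s'}<C2^r$.

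A commit by agent $s'$ has at most $2^{s'}$ winners. So these $x$ commits have fewer than $C2^r/\Gamma=2^r/G$ winners in total. Including the first commit, agent $s'$ contributes at most $2\cdot2^r/G$ winners to the interval. There are at most $h$ lower agents and $a$ intervals, and $I=2ah$. ∎

### 4.3 Every Commit Makes Progress

**Lemma 4.6 (Progress).** *Suppose a round of agent $s$ ends with its own commit in root $i^*$, and let $E$ be the set selected by the round's first job. At least $\eta|E|$ members of $E$ are dead in root $i^*$.*

*Proof.* Suppose that $E\neq\emptyset$ and that fewer than $\eta|E|$ members are dead in root $i^*$. Call a member a *survivor* if it is alive in root $i^*-1$.

Let $U$ be the set of words written after the snapshot of the first job and before root $i^*$. Every member of $E$ with a word in $U$ is dead, and each member has at most $\kappa$ words. Hence
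$$\sum_{u\in U}d(u)\le\kappa\eta|E|.$$

*Bounding the losses.* Consider a job of class $r$ in this round with $2^r\ge G$. Let $K$ be a subset of its set $H'$ that satisfies (1) for a given $j$. The members of $K$ are alive in the job's snapshot. So each non-survivor in $K$ has a word written after that snapshot and before root $i^*$. These words lie in $U$, and by Lemma 4.5 there are at most $\kappa I2^r/G$ of them. Summing (1) over these words, the number of non-survivors in $K$ is at most
$$\frac{\kappa\eta|E|}{2^j}+\frac{\theta\kappa I2^r}{G}\ \le\ \frac1{8Z}\left(\frac{|E|}{2^j}+2^r\right). \tag{2}$$

*The halvings.* Let $H_0=E$, and let $H_j$ be the result of the $j$-th halving. We show by induction that
$$|H_j|\ge(1-\delta)^{2j}|E|/2^j,\qquad H_j\text{ has at least }(1-\delta)|H_j|\text{ survivors}. \tag{3}$$
Since $j\le h$, we have $(1-\delta)^{2j+1}\ge1-(2h+1)\delta\ge1/2$.

For $j=0$, (3) follows from $\eta\le\delta$. For $j\ge1$, let $H_j=\mathrm{Halve}(H')$ be computed at class $r$. Only dead requests are removed between halvings, so $H'$ contains all survivors of $H_{j-1}$. Together with $|H_j|\ge(1-\delta)|H'|/2$, this gives the first half of (3), and hence $|E|/2^j\le2|H_j|$.

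Case (b) did not apply, so $|H'|>2^{r-1}$ and $2^r\le8|H_j|$. By (2), $H_j$ has at most $10|H_j|/(8Z)\le\delta|H_j|$ non-survivors. This proves (3).

*The winners.* Let $H'$, $r$ and $j$ now refer to the last job of the round. By (3), $H'$ contains at least $|E|/2^{j+1}\ge|E|/(2\Delta)$ survivors. By Lemma 4.1, every group that contains a survivor has a winner.

In case (a) there is one winner, and $G\ge|H'|\ge|E|/(2\Delta)$.

In case (d) let $M=\mathrm{Thin}(H')$. Both $|E|/2^j$ and $2^r$ are at most $2|H'|$. By (2), $M$ has at most $|H'|/(2Z)\le|M|/2$ non-survivors. So there are at least $|M|/(2G)\ge|H'|/(2ZG)$ winners.

In both cases the number of winners is at least $|E|/(4\Delta ZG)$.

*The effect of the winners.* Each winner writes a heavy word, and these words are distinct by (A2). A heavy word lies in $W_e$ for more than $\Delta/2$ members $e$ of $E$, all of which are dead in root $i^*$. Each member is counted at most $\kappa$ times. So at least $|E|/(8\kappa ZG)=\eta|E|$ members are dead, a contradiction. ∎

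**Corollary 4.7.** *After an agent has made $B$ commits with one batch, every member of the batch is dead.*

*Proof.* Otherwise $E$ is nonempty in each of the $B$ rounds that end in these commits. There are at most $h+1$ values of $\Delta$, so one of them occurs in at least $(h+1)/\eta$ of the rounds.

The counts $w(u)$ never increase with time. Hence the sets $E$ of these rounds are nested. By Lemma 4.6, each has at most $1-\eta$ times the size of the previous one. The last has size at most $2^h(1-\eta)^{(h+1)/\eta-1}\le2^h\exp(-h)<1$, a contradiction. ∎

### 4.4 Every Request Is Answered

Say that a request is *promoted from level $s$ at $\nu$* if, after its $T$ iterations at level $s$, its process next reads a root in which the request is alive and $\nu_s=\nu$. For $s\ge1$, the process then announces the request in $Ann[s-1,\nu]$. Axiom (A4) says that no request is promoted from level 0.

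If (A4) fails in some execution, cut that execution just after the first final read that violates it. In the executions that remain, a process overwrites its announcement of a request only after the request is dead.

**Lemma 4.8.** *In such an execution, the following hold for every $s\in\{0,\dots,h\}$.*

1. *The views taken in a reload of agent $s$ contain at most $2^s$ requests.*
2. *From the completion of a request's announcement at level $s$, and for as long as the request is alive, fewer than $\Lambda$ rounds of agent $s$ begin.*
3. *For every $\nu$, fewer than $2^{s-1}$ requests are promoted from level $s$ at numbers in $[\nu-\Lambda,\nu]$.*

*Proof.* We use downward induction on $s$.

*Part 1.* Agent $h$ reads the single array $Ann[h,0]$, which has $n\le2^h$ cells. For $s<h$, apply part 3 for $s+1$.

*Part 2.* The request $e$ has been announced at every level $s'\ge s$. We claim that each agent $s'\ge s$ commits fewer than $3B$ times in the period considered.

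Suppose otherwise. Its first $2B$ commits in the period include two reloads. The tick making the second began after the announcements of $e$ were complete.

That reload reads the array holding $e$. This is clear for $s'=h$. For $s'<h$, the array's index is a value of $\nu_{s'+1}$ that was read after $e$ had been announced at level $s'+1$. By part 2 for $s'+1$, that round number has since grown by less than $\Lambda$.

By part 1 for $s'$, the new batch contains $e$. By Corollary 4.7, $e$ is dead after $B$ further commits. This contradiction proves the claim.

A round of agent $s$ begins only with a commit by an agent $s'\ge s$. So fewer than $3B(h+1)=\Lambda$ rounds begin.

*Part 3.* By part 2, the $T$ iterations at level $s$ of each such request take place while $\nu_s\in[\nu-2\Lambda,\nu]$. By Corollary 4.4, these rounds can be split into at most $P$ intervals, each having a phase of quota at most $\Gamma2^s$ present throughout. By Lemma 4.2, fewer than $P\Gamma2^s$ iterations in total lie within single intervals.

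The iterations of one request are disjoint in time, so fewer than $P$ of them cross a boundary between intervals. Each promoted request thus accounts for at least $T-P=2P\Gamma$ of the iterations just counted. There are therefore fewer than $2^{s-1}$ such requests. ∎

For $s=0$, part 3 says that no request is promoted from level 0. Hence (A4) holds.

**Proof of Theorem 1.1.** Axioms (A1)–(A4) hold, so Theorem 3.1 gives strong linearizability of *mread* and *mcas*.

An *mcas* performs $O(\kappa h)$ lookups, at most $h+1$ announcements and at most $(h+1)T$ iterations. An iteration serves at most $2(h+1)$ phases, each with a small number of cheap tasks, and performs two ticks. A tick takes $O(h+\Lambda)$ views and writes a record of that size. All parameters are small, so *mcas* is cheap, and so is *mread*. Theorem 3.2 adds *mwrite* within the same bound. ∎

## 5 Related and Future Work

**Implementations of MCAS.** The descriptor-based line of work that starts with Harris et al. [HFP02] reduces the number of CAS instructions [GKMZ20] or the cost of contention in practice [USI26], and remains lock-free. In [HFP02, GKMZ20], readers may work out a value from a descriptor without finishing its write-back. Our open commits apply that idea to a whole batch.

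Attiya and Dagan [AD01] and Afek et al. [AMTT97] bound how far contention propagates in the conflict graph. The wait-free locks of Ben-David and Blelloch [BB22] and of Che [Che26] have bounds that grow at least linearly with contention, which can be $n$. The randomized DCAS algorithms [GJW21, BGW24] have much smaller bounds than ours, independent of $m$, under the weaker guarantee described in the introduction.

**Polylogarithmic wait-free objects.** The construction of Afek, Dauber and Touitou [ADT95] yields $O(\log n)$ steps for any object, as Jayanti [Jay98] observed, but only with words of $\Omega(n\log n)$ bits. With short words, polylogarithmic bounds are known for particular objects, including fetch-and-increment [ERW12] and queues [NR23]. Their responses can be read off from counts along an ordering tree. The outcome of an MCAS can depend on a long chain of conflicts among its predecessors.

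**Techniques we build on.** Double refresh comes from [ADT95, Jay02], and immutable views of a tree appear in [FR24]. Executing a stage is the Write-All problem, for which dispersers and progress trees are established tools [CK05, ABGG12]. Running concurrent operations as parallel batches was studied by Agrawal et al. [A+14], who rely on control of the scheduler. Geometrically sized background computations are standard in deamortization [Ove83].

Rounding by repeated balanced halving is used for distributed matching by Fischer [Fis17]. Our choice of signs is a second-moment derandomization in the spirit of Luby [Lub93], and Thin is a variant of Linial's colouring [Lin92]. Adding writes through a second cell follows the pattern of [AGW14].

The new ingredients are the cascade of batches with its counting argument, the analysis of halving under interference, and the eligibility rule that bounds both waiting and the depth of deferred checks.

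**Open problems.** We do not know the right exponent, or whether the factor $\log m$, which comes from the tries, can be removed. The tables of Lemma 2.2 are fixed in advance by an existence argument, and we have not bounded local computation. Space remains to be bounded. Finally, all operations access `Root`, and it is open whether a disjoint-access-parallel algorithm can achieve a polylogarithmic worst-case bound.

## 6 Conclusions

An MCAS operation never needs to do more than polylogarithmically much helping, for any polylogarithmic number of entries and polynomially many words. Neither randomization nor amortization is required. Up to a factor polylogarithmic in the numbers of processes and words, single-word CAS therefore gives the same step complexity as DCAS and its multi-word extensions.

## A Construction of the Subroutines

### A.1 Proof of Lemma 2.1

Take a complete binary tree over the cells. Each node holds a pointer to an immutable record, and the null pointer stands for a subtree of zero weights. A leaf record holds the content of its cell. An inner record holds pointers to records of the two children, and their total weight.

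To *refresh* a node, read it, read its children, and try to CAS in a fresh record built from them. To set a cell, write its leaf and then refresh each ancestor twice, from the bottom up. A view is the record at the top, and selection descends from it by weights.

A successful refresh reads the children after the preceding successful refresh of that node has ended. By induction on height, the successive records of a node therefore show contents that are no older than before. During two consecutive refreshes by one process, some refresh both begins and succeeds, by the argument used for ticks in Lemma 4.2. So each ancestor shows the new content, or a later one, by the time the set moves past it. ∎

### A.2 Proof of Lemma 2.2

Let $D=\lceil\log_2(nY)\rceil+2$. Give each label $D$ independent uniform elements of $\{1,\dots,y\}$. The probability that the bundles of some $y$ labels all lie in some set of size less than $y/2$ is at most $(nY)^y\,2^y\,2^{-Dy}<1$. So a suitable assignment exists. ∎

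### A.3 Proof of Lemma 2.3

Number the members of $H$ from 0.

*Halve.* For each word $u$, list the members with $u\in R_e$, and separately those with $u\in W_e$. Cut each list into *blocks* of exactly $\theta$ members, leaving a remainder of fewer than $\theta$. Let $v_e$ be the incidence vector of $e$ over the blocks. Then $\|v_e\|_2^2\le2\kappa$, and there are at most $2\kappa|H|/\theta$ blocks.

We choose signs $\chi_e\in\{\pm1\}$ in $h$ passes, starting with all signs positive. Pass $t$ treats the aligned intervals of $2^t$ member numbers. Let $x$ and $y$ be the sums of $\chi_ev_e$ over the two halves of such an interval. If $\langle x,y\rangle>0$, flip all signs in the second half. The sum over the interval then has squared norm at most $\|x\|_2^2+\|y\|_2^2$.

The final sum $z=\sum_e\chi_ev_e$ therefore has $\|z\|_2^2\le2\kappa|H|$. By Cauchy–Schwarz,
$$\|z\|_1\le2\kappa|H|/\sqrt\theta=\delta|H| .$$

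Keep the members with the more frequent sign. In each block with more than $\theta/2$ kept members, delete all but the first $\theta/2$ of them. The excess of a block is at most half the absolute value of its coordinate in $z$. So at most $\delta|H|/2$ members are deleted, and at least $(1-\delta)|H|/2$ remain. If more than $\lceil|H|/2\rceil$ remain, keep only the first $\lceil|H|/2\rceil$.

A list of length $x$ retains at most half of each block, together with its remainder. This is at most $x/2+\theta/2$ members.

*Thin.* A member $e$ is hit by at most $\kappa(\theta+1)$ others. The difference between the numbers of two members has at most $h$ distinct prime factors. Put $q=\kappa(\theta+1)h+1$. Among the first $q$ primes there is then one that divides no difference between $e$ and a member hitting $e$. Let $\pi_e$ be the least such prime.

Give $e$ the colour $(\pi_e,\ e\bmod\pi_e)$. A member that hits $e$ has a different colour, so every colour class is independent. The $q$-th prime is at most $q^2$, so there are at most $q^3=Z$ colours. Take the first largest class. ∎

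### A.4 Proof of Lemma 2.4

An array of $L$ items can be sorted in $O(\log^2L)$ stages of $O(L)$ tasks by Batcher's network [Bat68]. Prefix sums and maxima within sorted runs, and hence compaction, take $O(\log L)$ such stages by repeated doubling. Every stage writes a fresh array. In a job of class $r$, all arrays of items have length $O(\kappa2^r)$. Surplus tasks, and the stages of cases that do not apply, do nothing.

*Lookups.* A trie search takes $O(\log(m+n))$ steps. Computing the winner of a group takes at most $G\kappa(h+1)$ searches in the saved tries, and no further lookups. In case (a) there is only one group. In case (d) the job also outputs a sorted table that maps each written word to the group of its unique writer. A lookup is therefore cheap.

*Selection and filtering.* One task per batch position fetches its request from the at most $\Lambda+1$ views. One task per request tests it by $\kappa$ lookups in the snapshot. Sorting the pairs (word, writer) and counting within runs gives $w$, $\Delta$ and $E$.

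*Halve.* The blocks are obtained by sorting and prefix sums. In each pass, sort the at most $2\kappa|H|$ incidences by interval and block. Sums within runs give the coordinates of $x$ and $y$, and a second such sum gives the inner products. The deletions need one further count within each block.

*Thin.* One task per member finds the members that hit it, by binary search among the sorted pairs (word, writer), and computes its colour. Sorting by colour gives a largest class.

*Closing.* One task per group computes the winner and outputs its at most $\kappa$ records. The records are sorted by word. One task per record then writes the new trie nodes on the path to its word.

The node for a prefix is stored at an address determined by the job and the prefix. A child pointer leads to a new node if some record has the extended prefix, which is decided by binary search. Otherwise it is copied from the old trie. Tasks that share a prefix thus write identical contents. If there are no records, the output is the old trie.

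All tasks are cheap. We may take $C=O(\kappa)$, and every job has $O(h\log^2(\kappa2^h))$ stages. A stage has at most $\log_2(C2^h)+1$ phases, because the quota at least halves from one phase to the next. So $\Phi$ is small. The parameters $G,\Gamma,B,\Lambda$ do not affect the number of stages or tasks. ∎
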